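# The Kontsevich–Zagier conjecture for exponential integrals of Laurent polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the integrals of $ge^f$ over products of intervals and circles, where $f$ and $g$ are Laurent polynomials with algebraic coefficients. We prove that every algebraic relation among these numbers follows from Stokes' formula, applied to integrands of the same kind. The result is unconditional, holds in all dimensions, and extends to families over any affine variety. It proves the exponential period conjecture for a ring containing all values of Siegel's hypergeometric E-functions at algebraic points.

## 1. Introduction

### 1.1 Results

Kontsevich and Zagier conjectured that all relations among periods follow from the rules of calculus, and they proposed extending the theory to exponential periods [KZ, §1.2, §4.3]. Fresán and Jossen formulated the exponential period conjecture precisely [FJ, Conjecture 1.3.2]. We prove a strong form of it for the following class of integrals.

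For a $\mathbb Q$-algebra $\Lambda$, put
$$R_\Lambda=\Lambda[x_1,x_2,\dots,y_1^{\pm1},y_2^{\pm1},\dots],\qquad A(\Lambda)=\bigoplus_{f\in R_\Lambda}R_\Lambda\,e^f .$$
Elements of $A(\Lambda)$ are finite formal sums, with the usual rules of differentiation and substitution. We call the $x_i$ *interval variables* and the $y_j$ *circle variables*. For $F$ involving only $x_1,\dots,x_a,y_1,\dots,y_b$, set
$$I(F)=\int_{[0,1]^a}\oint_{|y_1|=\dots=|y_b|=1}F\;dx_1\cdots dx_a\,\frac{dy_1}{2\pi i y_1}\cdots\frac{dy_b}{2\pi i y_b}.$$
The *Stokes operators* are
$$\delta_{x_i}G=\frac{\partial G}{\partial x_i}-G|_{x_i=1}+G|_{x_i=0},\qquad \delta_{y_j}G=y_j\frac{\partial G}{\partial y_j}.$$
Clearly $I\circ\delta_v=0$ for every variable $v$.

**Theorem A.**

1. *If $F\in A(\overline{\mathbb Q})$ and $I(F)=0$, then $F$ is a finite sum $\sum_v\delta_vG_v$ with $G_v\in A(\overline{\mathbb Q})$.*
2. *More generally, let $S$ be a reduced affine variety over $\overline{\mathbb Q}$, possibly singular. If $F\in A(\mathcal O(S))$ and $I(F)$ vanishes on $S(\mathbb C)$, then $F=\sum_v\delta_vG_v$ with $G_v\in A(\mathcal O(S))$.*

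The $G_v$ may involve more variables than $F$. A product of integrals is an integral in disjoint variables. Hence $\mathbf P=I(A(\overline{\mathbb Q}))$ is a ring, and Theorem A accounts for all polynomial relations in it.

The ring $\mathbf P$ contains the values at algebraic points of all hypergeometric E-functions. It also contains those of every series $\sum c_nt^n/n!$ for which $\sum c_nq^n$ is the diagonal of an algebraic power series (Proposition 7.1).

**Corollary B.** *The period map of Fresán and Jossen is injective on the $\overline{\mathbb Q}$-algebra of formal exponential periods generated by these integrals.*

We also prove a functional statement. Let $\mathcal A(\Lambda)\subset R_\Lambda[[t]]$ be the $R_\Lambda[t]$-span of the series $e^{tf}$, for $f\in R_\Lambda$. The map $I:R_\Lambda\to\Lambda$ is purely algebraic, and we apply it to power series term by term.

**Theorem C.** *Let $k$ be a field of characteristic $0$ and let $\Lambda=k[z_1,\dots,z_m]$, with $m\ge0$. The kernel of $I:\mathcal A(\Lambda)\to\Lambda[[t]]$ is $\sum_v\delta_v\mathcal A(\Lambda)$.*

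We do not prove the full exponential period conjecture. Our results say nothing about general classical periods or about non-compact cycles.

### 1.2 Previous results

*Numbers.* Huber and Wüstholz proved the period conjecture for linear relations among one-dimensional classical periods [HW]. The Lindemann–Weierstrass theorem gives the exponential period conjecture for the numbers $e^\alpha$ with $\alpha$ algebraic [FJ]. This is the case of Theorem A(1) in which $F$ involves no variables. Adamczewski and Delaygue described the relations among sine and cosine values [AD]. Schanuel's conjecture, of which OpenAI announced a proof in 2026, concerns values of the exponential function. It does not address numbers such as $J_0(1)=I(e^{(y-1/y)/2})$.

*E-functions.* Building on work of Siegel, Shidlovskii and André [An], Beukers proved that relations among values of E-functions at regular points lift to functional relations [Be]. Adamczewski and Faverjon deduced that every algebraic relation among E-values has a functional origin [AF1]; see [AF2] for the current state of this theory. These theorems do not say that the functional relations come from the rules of calculus.

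*Series of periods.* Ayoub reformulated the classical conjecture using Stokes' formula alone, and proved its analogue for series of classical periods [Ay1, Ay2]. His theorems concern formal series with algebraic integrands, and do not give the statement for numbers.

To my knowledge, Theorems A and C and Corollary B are new. In Theorem A neither the dimension of the integrals nor the degree of the relations is bounded. Its conclusion is also more precise than the motivic conjecture, since it needs no auxiliary varieties and no changes of variables.

### 1.3 Method

Our proof has two parts. The first resembles, and the second adapts, the strategy by which Terenzi constructs the tensor product of perverse Nori motives [Te, §1].

First, when an operation is not defined on the standard generators of a universal object, one restricts to generators on which it is defined. One then proves that the smaller presentation gives the same object. Our universal object is Ayoub's space of formal period series. Our operation is the Borel transform followed by evaluation at $t=1$. It has no algebraic meaning on Ayoub's generators, but it is evident on $\mathcal A(\Lambda)$. Section 3 compares the two presentations, and is the core of the paper.

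Second, one passes from fields to arbitrary bases. One applies the field case at the generic point, glues across a principal divisor, and inducts on the dimension. We do this in Sections 4 and 6, with a formal Cauchy integral in place of Beilinson's gluing functors.

Our objects are vector spaces rather than categories. We therefore prove the analogues of Terenzi's statements directly and invoke none of his theorems.

## 2. Notation and the two main inputs

In Sections 2–4, $\Lambda$ is a polynomial ring in $m\geq 0$ variables over a field of characteristic $0$, and $R=R_\Lambda$. For a finite set $V$ of variables, let $R^V\subset R$ be the subring involving only $V$. Inside $R^V[[q]]$, consider

- $B_1^V=R^V[q]\big[(1-qf)^{-1}:f\in R^V\big]$;
- $B_2^V=(1+qR^V[q])^{-1}R^V[q]$;
- $B_3^V$, the ring of series algebraic over the fraction field of $R^V[q]$.

Put $B_i=\bigcup_VB_i^V$ and $B(\Lambda)=B_3$. The Laplace transform $\mathcal L(\sum c_nt^n/n!)=\sum c_nq^n$ satisfies
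$$\mathcal L(t^ne^{tf})=n!\,q^n(1-qf)^{-n-1}.$$
Put $B_0=\mathcal L\mathcal A(\Lambda)$, and define $\mathcal A^V$ and $B_0^V$ using $R^V$. Then $B_0\subset B_1\subset B_2\subset B_3$.

All these spaces are stable under the derivations $\partial_v$ and the substitutions $x_i=\epsilon$, for $\epsilon\in\{0,1\}$. To see that substitution preserves $B_3$, first divide an algebraic equation by the largest power of $x_i-\epsilon$ dividing all its coefficients. These operations and $I$ commute with $\mathcal L$.

For a space $W$ stable under the Stokes operators, write $W_\delta=W/\sum_v\delta_vW$. The class of $F$ is denoted $[F]$. A variable is *fresh* if it does not occur in the data at hand.

**Ayoub's theorem** [Ay2, §1.2]. *Let $k$ be a field of characteristic $0$. Consider the Laurent series in $q$ with coefficients in some $R_k^V$ that are algebraic over the fraction field of $R_k^V[q]$. On this space, the kernel of $I$ is spanned by the images of the Stokes operators.*

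Discarding polar parts preserves algebraicity and commutes with the $\delta_v$. Hence $I:B(k)_\delta\to k[[q]]$ is injective.

An *E-function* is a series $\sum c_nt^n/n!\in\overline{\mathbb Q}[[t]]$ that satisfies a nonzero linear differential equation over $\overline{\mathbb Q}(t)$, and for which $(c_0,\dots,c_n)$ has logarithmic height $O(n)$.

**Beukers' theorem** [Be, Corollary 1.4]. *Let $\mathbf E=(E_1,\dots,E_r)^{\mathsf T}$ be a vector of E-functions, linearly independent over $\overline{\mathbb Q}(t)$, with $\mathbf E'=M\mathbf E$ for a matrix $M$ over $\overline{\mathbb Q}(t)$. If $\alpha\in\overline{\mathbb Q}^\times$ is not a pole of $M$, then the $E_i(\alpha)$ are linearly independent over $\overline{\mathbb Q}$.*

## 3. The small presentation

**Theorem 3.1.** *The map $\mathcal L:\mathcal A(\Lambda)_\delta\to B(\Lambda)_\delta$ is injective, and $I(B_0)=I(B_3)$.*

For $i=0,1,2$ and each finite $V$, we construct a linear map $\rho:B_{i+1}^V\to(B_i)_\delta$ with the following properties:

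- **(R1)** $\rho(F)=[F]$ for $F\in B_i^V$;
- **(R2)** $\rho\circ\delta_v=0$ for $v\in V$;
- **(R3)** $I\circ\rho=I$.

This suffices. Suppose $F\in B_i$ equals $\sum\delta_vG_v$ with $G_v\in B_{i+1}$. Choose $V$ containing all variables involved. Then $[F]=\rho(F)=0$. Property (R3) gives $I(B_i)=I(B_{i+1})$.

**Lemma 3.2.** *Let $i\ge1$ and let $w\in V$ be a circle variable. Suppose $H$ lies in the ring defined like $B_i^V$, but with $w^{-1}$ omitted from $R^V$. Then $[wH]=0$ in $(B_i)_\delta$. The same holds with $w$ and $w^{-1}$ exchanged.*

*Proof.* For a fresh interval variable $u$,
$$wH(w)=\delta_w\big(wH(uw)\big)-\delta_u\big(uwH(uw)\big).$$
Exchanging $w$ and $w^{-1}$ only changes the sign of $\delta_w$. ∎

### Step 1: from $B_1$ to $B_0$

We show that existence and uniqueness for the equation $(\partial_t-f)F=G$ hold modulo Stokes relations.

Let $U$ be the set of all interval variables outside $V$, and put
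$$Q=\mathcal A^{V\cup U}\Big/\sum_{u\in U}\delta_u\mathcal A^{V\cup U}.$$
This is a module over the commutative ring $R^V[\partial_t]$. Integration over $U$ defines a module map $I_U:Q\to R^V[[t]]$.

Fix $f\in R^V$. For $F\in\mathcal A^{V\cup U}$ and a fresh $u\in U$, consider Duhamel's integrand
$$TF=t\,e^{(1-u)tf}F(ut)\in\mathcal A^{V\cup U}.$$
Direct differentiation gives the following identities, where $\equiv$ means equality in $Q$:
$$(\partial_t-f)TF=\partial_u\big(u\,e^{(1-u)tf}F(ut)\big)\equiv F,\tag{1}$$
$$T(\partial_t-f)F=\partial_u\big(e^{(1-u)tf}F(ut)\big)\equiv F-e^{tf}F(0).\tag{2}$$

By (1), the operator $\partial_t-f$ is surjective on $Q$.

To find its kernel, suppose $(\partial_t-f)F=\sum\delta_{u'}G_{u'}$ with $u'\in U$. Choose $u$ fresh for all these data. Then $T$ commutes with the $\delta_{u'}$, so (2) gives $F\equiv e^{tf}F(0)$. Since
$$u^n=\frac1{n+1}+\delta_u\frac{u^{n+1}}{n+1},$$
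we get $F\equiv e^{tf}I_U(F(0))$. So the kernel on $Q$ is $R^Ve^{tf}$, and $I_U$ maps it isomorphically onto the kernel on $R^V[[t]]$.

The operator $\partial_t-f$ is also surjective on $R^V[[t]]$. For $D=\prod_j(\partial_t-f_j)$ with $f_j\in R^V$, both modules therefore have exact sequences
$$0\to\ker(\partial_t-f)\to\ker\big(D(\partial_t-f)\big)\to\ker D\to0 .$$
By induction on the number of factors, $I_U$ identifies the two kernels of $D$.

Let $Q'\subset Q$ be the union of these kernels over all $D$. A series $E$ is killed by $\prod_{j=1}^n(\partial_t-f_j)$ exactly when $\prod_j(1-qf_j)\cdot\mathcal LE$ is a polynomial of degree less than $n$. Since factors with $f_j=0$ are allowed, we obtain a bijection
$$\mathcal LI_U:Q'\xrightarrow{\ \sim\ }B_1^V .$$
Define $\rho$ as its inverse followed by $Q'\to\mathcal A(\Lambda)_\delta\cong(B_0)_\delta$.

Property (R3) is clear. Property (R1) holds because $Q'$ contains the image of $\mathcal A^V$.

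For $v\in V$, the derivation $\partial_v$ acts on $Q$ and commutes with $I_U$. So do the substitutions $v=0,1$ when $v$ is an interval variable. The substitutions clearly preserve $Q'$. The derivation does too: if $D\xi=0$, then $D\partial_v\xi=-(\partial_vD)\xi$, so $D^2\partial_v\xi=0$. Thus the bijection commutes with $\delta_v$, which proves (R2).

### Step 2: from $B_2$ to $B_1$

Take a circle variable $w\notin V$, and put
$$O=R^V[w,q]\big[(1-qf)^{-1}:f\in R^V[w]\big].$$
Setting $w=q$ identifies $O/(w-q)$ with $B_2^V$. For $h\in O$, define
$$\rho(h|_{w=q})=\Big[\frac{h}{1-q/w}\Big]\in(B_1)_\delta .$$
This is well defined, because $(w-q)h$ is sent to $[wh]$, which vanishes by Lemma 3.2.

Property (R2) is immediate. For (R3), note that the constant term in $w$ of $h\sum_n(q/w)^n$ is $h|_{w=q}$. Finally, for $h\in B_1^V$ the difference
$$\frac{h}{1-q/w}-h=w^{-1}\frac{qh}{1-q/w}$$
has class zero by Lemma 3.2. This proves (R1).

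### Step 3: from $B_3$ to $B_2$

We write algebraic series as residues of rational ones, as Furstenberg and Denef–Lipshitz do [DL]. The point is to prove that the result is canonical modulo Stokes relations.

A *chart* consists of circle variables $w=(w_1,\dots,w_n)$ outside $V$ and polynomials $\phi_1,\dots,\phi_n\in R^V[q,w]$. The equations
$$\Phi_i:=w_i-q\phi_i=0$$
have a unique solution $w(q)\in(qR^V[[q]])^n$. Put $O_w=(1+qR^V[q,w])^{-1}R^V[q,w]$, and let $\mathrm{ev}:O_w\to R^V[[q]]$ be evaluation at $w(q)$.

The map $R^V[q]/(q^N)\to O_w/(\Phi,q^N)$ is surjective, because it is surjective modulo $q$. It has $\mathrm{ev}$ as a left inverse, so it is bijective. The ring $O_w$ is Noetherian, with $q$ in its Jacobson radical. Krull's intersection theorem therefore gives
$$\ker(\mathrm{ev})=(\Phi_1,\dots,\Phi_n).\tag{3}$$

**Lemma 3.3.** *Every finite subset of $B_3^V$ lies in $\mathrm{ev}(R^V[q,w])$ for some chart.*

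*Proof.* We use the normalization argument of Artin and Mazur [AM]. Let $C$ be the normalization of the $R^V[q]$-algebra generated by the given series. It is of finite type, and it lies in the normal domain $R^V[[q]]$. Put $\mathfrak p=C\cap qR^V[[q]]$, so that $C/\mathfrak p=R^V$.

Let $\mathfrak m\supset\mathfrak p$ be a maximal ideal, and put $\mathfrak n=\mathfrak m\cap R^V[q]$. The inclusion $C\subset R^V[[q]]$ induces a surjection $\widehat{C_{\mathfrak m}}\to\widehat{R^V[q]_{\mathfrak n}}$. Both rings have the same dimension, because the series are algebraic. The first is a domain, by Zariski's theorem on the analytic irreducibility of normal varieties. So the surjection is an isomorphism, and $\mathfrak pC_{\mathfrak m}=qC_{\mathfrak m}$.

It follows that some $c\in1+\mathfrak p$ annihilates $\mathfrak p/qC$. The ring $C'=C[1/c]\subset R^V[[q]]$ then satisfies $C'=R^V\oplus qC'$. Choose generators $c_1,\dots,c_n\in qC'$ of the $R^V[q]$-algebra $C'$. Each can be written $c_i=q\phi_i(q,c_1,\dots,c_n)$, and this gives the chart. ∎

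Given a chart, put
$$\kappa_\phi=\det\Big(\frac{\partial\Phi_i}{\partial w_j}\Big)\prod_i\frac{w_i}{\Phi_i}.$$
This lies in $B_2$, since $w_i/\Phi_i=(1-q\phi_i/w_i)^{-1}$. For $b=\mathrm{ev}(h)\in B_3^V$, we set
$$\rho(b)=[h\kappa_\phi]\in(B_2)_\delta .$$

**(a) Independence of $h$.** We have
$$\Phi_ih\kappa_\phi=w_i\cdot h\det(\partial\Phi/\partial w)\prod_{j\ne i}\frac{w_j}{\Phi_j}.$$
The factor multiplying $w_i$ does not involve $w_i^{-1}$. Now apply Lemma 3.2 and (3).

**(b) A derivative formula.** Let $\partial$ be $\partial_x$ or $y\partial_y$, for a variable in $V$. The matrix $\partial\Phi/\partial w$ is the identity modulo $q$. So there are unique $a_j\in O_w$ such that $\xi=\partial+\sum a_j\partial_{w_j}$ kills every $\Phi_i$. Differentiating $\Phi(w(q))=0$ shows that $\mathrm{ev}(\xi h)=\partial\,\mathrm{ev}(h)$.

Write $d$ for the differential in the variables $w$. Then
$$\kappa_\phi\,\frac{dw_1}{w_1}\wedge\dots\wedge\frac{dw_n}{w_n}=\frac{d\Phi_1}{\Phi_1}\wedge\dots\wedge\frac{d\Phi_n}{\Phi_n}.$$
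The Lie derivative along $\xi$ kills this relative form. Taking the Lie derivative of $h$ times the form gives
$$(\xi h)\kappa_\phi=\partial(h\kappa_\phi)+\sum_j\delta_{w_j}\big(a_jh\kappa_\phi/w_j\big).\tag{4}$$

**(c) If $H\in B_2$ does not involve $w$, then $[H\kappa_\phi]=[H]$.** Let $u$ be a fresh interval variable. Apply (4) over $V\cup\{u\}$ to the chart $u\phi$, with $\partial=\partial_u$ and $h=1$. Multiplying by $H$ gives $[\partial_u(H\kappa_{u\phi})]=0$. The Stokes relation in $u$ now gives $[H\kappa_\phi]=[H\kappa_0]=[H]$.

**(d) Independence of the chart.** Let $h$ and $h'$ represent $b$ in charts $\phi$ and $\phi'$ with disjoint variables. Their union is a chart, with associated factor $\kappa_\phi\kappa_{\phi'}$. Using (c), then (a), then (c) again,
$$[h\kappa_\phi]=[h\kappa_\phi\kappa_{\phi'}]=[h'\kappa_\phi\kappa_{\phi'}]=[h'\kappa_{\phi'}].$$
If the variables overlap, compare both charts with a third one in fresh variables.

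Thus $\rho$ is well defined, and it is linear by Lemma 3.3. The empty chart gives (R1).

By (4), $\rho(\partial b)=[\partial(h\kappa_\phi)]$. The series $b|_{x=\epsilon}$ is represented by $h|_{x=\epsilon}$ in the chart $\phi|_{x=\epsilon}$. Hence $\rho(\delta_vb)=[\delta_v(h\kappa_\phi)]=0$, which is (R2).

For each $N$, choose $h_N\in R^V[q]$ congruent to $h$ modulo $(\Phi,q^N)$. By (a) and (c),
$$I(h\kappa_\phi)\equiv I(h_N)\equiv I(b)\pmod{q^N}.$$
This proves (R3) and completes the proof of Theorem 3.1. ∎

## 4. Gluing across a divisor

Let $\Lambda=k[z_1,\dots,z_m]$ with $m\ge1$, and let $K$ be its fraction field. Write $z=z_m$ and $\Lambda'=k[z_1,\dots,z_{m-1}]$.

Apply Lemma 3.3 over $K$ to write $b=\sum b_nq^n\in B(K)$ as $\mathrm{ev}(h)$, with $h$ a polynomial. Solve $w=q\phi$ recursively. This expresses $b_n$ as a polynomial over $\mathbb Z$, of degree at most $n+1$, in the coefficients of $h$ and $\phi$. Two facts follow.

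- For some nonzero $p\in\Lambda$, all $b_n$ lie in $R_{\Lambda[1/p]}$. We then call $b$ *$p$-integral*.
- For some constant $C$, we have $\deg_zb_n\le C(n+1)$ for all $n$.

After a linear change of coordinates and a rescaling, any nonzero $p$ is monic in $z$. Then $\Lambda[1/p]\subset\Lambda'((z^{-1}))$. Let $\mathrm{pol}:\Lambda[1/p]\to\Lambda$ discard the negative powers of $z$. We apply it to series term by term.

**Proposition 4.1.** *Let $p\in\Lambda$ be monic in $z$.*

1. *If $b\in B(K)$ is $p$-integral, then $\mathrm{pol}(I(b))\in I(B(\Lambda))$.*
2. *If $b\in B(\Lambda)$ equals $\sum\delta_vG_v$ with $p$-integral $G_v\in B(K)$, then $[b]=0$ in $B(\Lambda)_\delta$.*

*Proof.* Choose a set of variables $V$ and a constant $C\ge0$ that work for all the series involved. Take an integer $N>C$ and a fresh circle variable $w$. Expand $b_n=\sum_jb_{n,j}z^j$, and put
$$b^\sharp=b(z=w/\tau,\ q=\tau^N)=\sum_{n,j}b_{n,j}\,w^j\tau^{Nn-j}\in R^V_{\Lambda'}[w^{\pm1}]((\tau)).$$
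Since $N>C$, only finitely many terms contribute to each power of $\tau$.

The substitution $\sharp$ is a ring homomorphism on the series with $\deg_zb_n\le Cn+O(1)$. It is injective on $R^V_\Lambda[q]$. Hence $b^\sharp$ is algebraic.

Let $\sigma(\sum c_e\tau^e)=\sum_{n\ge0}c_{Nn}q^n$. This operation preserves algebraicity, as one sees by averaging over $N$-th roots of unity. Define the formal Cauchy integrand
$$\Gamma b=\sigma\Big(\frac{b^\sharp}{1-z\tau/w}\Big)\in B(\Lambda).$$
Its constant term in $w$ is $\mathrm{pol}(b)$. This proves (1).

Now suppose $b\in B(\Lambda)$. The terms of $b^\sharp/(1-z\tau/w)$ with non-positive exponent of $w$ sum to $b(z,\tau^N)/(1-z\tau/w)$, which is algebraic. Therefore
$$\Gamma b=b+wH_++w^{-1}H_-,$$
where $H_\pm$ are algebraic and their coefficients are polynomials in $w^{\pm1}$ respectively. Lemma 3.2 gives $[\Gamma b]=[b]$. The map $\Gamma$ commutes with $\delta_v$ for $v\in V$, so
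$$[b]=\sum_v[\delta_v\Gamma G_v]=0.$$
This proves (2). ∎

**Proof of Theorem C.** Consider the maps
$$\mathcal A(\Lambda)_\delta\xrightarrow{\ \mathcal L\ }B(\Lambda)_\delta\longrightarrow B(K)_\delta\xrightarrow{\ I\ }K[[q]].$$
They are injective by Theorem 3.1, Proposition 4.1(2) and Ayoub's theorem, respectively. For $m=0$ the middle map is the identity. ∎

From now on, $\Lambda_m=\overline{\mathbb Q}[z_1,\dots,z_m]$, with fraction field $K$. Put
$$\mathcal E_m=I(\mathcal A(\Lambda_m))\subset\Lambda_m[[t]].$$
This is a $\Lambda_m[t]$-module of entire functions of $(z_1,\dots,z_m,t)$, stable under all partial derivatives.

Theorem 3.1 says that $\mathcal L\mathcal E_m=I(B(\Lambda_m))$. Proposition 4.1(1) therefore gives
$$\mathrm{pol}(E/p)\in\mathcal E_m\quad\text{for all }E\in\mathcal E_m\text{ and all }p\in\Lambda_m\text{ monic in }z_m.\tag{5}$$

## 5. Evaluation at $t=1$

Write $\theta=t\partial_t$.

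**Lemma 5.1.** *Let $E\in\mathcal E_m$. The derivatives $\partial_t^nE$, for $n\ge0$, span a finitely generated $K[t^{\pm1}]$-module. For each $s\in\overline{\mathbb Q}^m$, the series $E(s,t)$ is an E-function.*

*Proof.* Both properties are stable under sums and under multiplication by $t$. So we may assume that $E=I(ge^{tf})=\sum c_nt^n/n!$, with $c_n=I(gf^n)$ and $f,g\in R^V$.

Let $X$ be the complement of $\{1-qf=0\}$ in $\operatorname{Spec}R^V_{K(q)}$. Let $Y\subset X$ be the union of the faces $x_i\in\{0,1\}$. By Stokes' formula, $I$ defines a linear map
$$H^{\dim X}_{\rm dR}(X,Y)\to K((q))$$
that intertwines the Gauss–Manin connection with $\partial_q$. Its image contains $\mathcal LE=I(g/(1-qf))$.

The Gauss–Manin connection is regular singular [De, II.7]. The relative case follows from the absolute one by the exact sequences for the faces. Hence $\mathcal LE$ is killed by an operator that is Fuchsian at $q=0$. We can write it as
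$$\sum_{j=0}^dq^jP_j(q\partial_q),\qquad P_0\ne0,\quad\deg P_j\le r:=\deg P_0 .$$
Comparing coefficients of $q^{n+d}$ gives
$$\sum_{j=0}^dP_j(\theta+d-j)\,\partial_t^{\,d-j}E=0.$$
The term of highest order is $c\,t^r\partial_t^{r+d}$ with $c\in K^\times$. This proves the first assertion.

The case $m=0$ gives a differential equation for $E(s,t)$. The numbers $c_n(s)$ lie in one number field, and their conjugates grow at most exponentially. For suitable positive integers $D$ and $a$, the integer
$$D^{n+1}\operatorname{lcm}(1,\dots,D(n+1))^a=e^{O(n)}$$
is a common denominator of $c_0(s),\dots,c_n(s)$. So $E(s,t)$ is an E-function. ∎

The next lemma is needed only when $m>0$. Bounding degrees by local exponents is a classical device; compare [BB].

**Lemma 5.2.** *Let $E_1,\dots,E_r\in\Lambda_m[[t]]$ be linearly independent over $K(t)$. Suppose $\mathbf E'=M\mathbf E$ for a matrix $M$ over $K[t^{\pm1}]$. Then the points $s\in\overline{\mathbb Q}^m$ at which the $E_i(s,t)$ are linearly independent over $\overline{\mathbb Q}(t)$ are Zariski dense.*

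*Proof.* We begin with a local estimate.

*Claim.* Let $N$ be a square matrix over $K[t^{\pm1}]$. There is a dense Zariski open set $U\subset\mathbb A^m$ such that, for each compact $\Omega\subset U(\mathbb C)$, there is a constant $C$ with the following property. If $s\in\Omega$, $a=\sum a_jt^j\in\mathbb C((t))$, and $\mathbf v\neq0$ is a vector over $\mathbb C((t))$ with
$$\theta\mathbf v=N(s)\mathbf v+a\mathbf v,$$
then $|\operatorname{ord}_t\mathbf v-a_0|\le C$.

To prove this, apply the Hukuhara–Turrittin–Levelt theorem [PS, Chapter 3], and truncate the gauge transformation at a high order. We obtain a matrix $T$ of Laurent polynomials in some $t^{1/e}$, over a finite extension of $K$, such that
$$T^{-1}NT-T^{-1}\theta T=\bigoplus_\alpha(\lambda_\alpha+J_\alpha)+O(t^{1/e}).$$
Here each $\lambda_\alpha$ is a scalar polynomial in $t^{-1/e}$ without constant term, and each matrix $J_\alpha$ is independent of $t$.

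Choose $U$ and a finite cover of $U$ on which the coefficients of $N$, $T$, $\lambda_\alpha$ and $J_\alpha$ are regular, and the lowest coefficient of $\det T$ is invertible. Specialize at a point above $s$. Put $\mathbf w=T^{-1}\mathbf v$ and $\nu=\operatorname{ord}_t\mathbf w$. The difference $\nu-\operatorname{ord}_t\mathbf v$ is bounded independently of $s$.

In a block where $\mathbf w_\alpha$ has order $\nu$, we have
$$(\lambda_\alpha+a)\mathbf w_\alpha=(\theta-J_\alpha)\mathbf w_\alpha+O(t^{\nu+1/e}).$$
So $\lambda_\alpha+a$ has no pole, and $\nu-a_0$ is an eigenvalue of $J_\alpha$. These eigenvalues are bounded over $\Omega$. The claim follows.

Now take an algebraic point $s$ at which $M$ is defined. Let $\mathcal R_s\subset\overline{\mathbb Q}(t)^r$ be the space of relations among the $E_i(s,t)$. It is stable under $\partial_t+M(s)^{\mathsf T}$.

Suppose $\mathcal R_s$ has dimension $d\ge1$. Let $\mathbf v$ be a generator of $\bigwedge^d\mathcal R_s$ whose coordinates are coprime polynomials. Then $\theta\mathbf v=N_d(s)\mathbf v+a\mathbf v$, where $N_d$ is a matrix over $K[t^{\pm1}]$ depending only on $M$ and $d$. Coprimality forces $a\in\overline{\mathbb Q}[t^{\pm1}]$ and $\operatorname{ord}_t\mathbf v=0$.

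Apply the claim at $t=0$ and at $t=\infty$, for each $d\le r$. Let $\Omega$ be a closed ball contained in all the resulting open sets. For $s\in\Omega$ we get $|a_0|\le C$ and $|\deg\mathbf v-a_0|\le C$, so $\deg\mathbf v\le2C$. Contracting $\mathbf v$ with $d-1$ suitable coordinate forms gives a nonzero relation whose coefficients are polynomials of degree at most $2C$.

The series $t^jE_i$ with $0\le j\le2C$ are linearly independent over $K$. So some maximal minor of their coefficient matrix is a nonzero element of $\Lambda_m$. We conclude that $\mathcal R_s=0$ at every algebraic point of $\Omega$ where this minor does not vanish. These points are Zariski dense. ∎

**Proposition 5.3.** *Theorem A holds for $S=\mathbb A^m$. In particular, Theorem A(1) holds.*

*Proof.* The series $e^{tf}$ are linearly independent over $R[t]$. So setting $t=1$ defines a map
$$\mathrm{sp}:\mathcal A(\Lambda_m)\to A(\Lambda_m),$$
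which commutes with the Stokes operators.

Let $F=\sum g_ie^{f_i}$ satisfy $I(F)=0$. Put $\widetilde F=\sum g_ie^{tf_i}$ and $E=I(\widetilde F)$. Then $E|_{t=1}=0$.

By Lemma 5.1, the derivatives $\partial_t^nE$ span a finitely generated $K[t^{\pm1}]$-module. It is torsion-free, hence free. After clearing denominators, it has a basis $E_1,\dots,E_r\in\mathcal E_m$. Thus
$$\mathbf E'=M\mathbf E,\qquad E=\sum a_iE_i,$$
where the $a_i$ and the entries of $M$ lie in $K[t^{\pm1}]$.

By Lemmas 5.1 and 5.2 and Beukers' theorem, the numbers $E_i(s,1)$ are linearly independent over $\overline{\mathbb Q}$ for a Zariski dense set of algebraic points $s$. Since $E(s,1)=0$, each $a_i$ vanishes at $t=1$. Clearing denominators gives
$$p\,t^eE=(t-1)E^*,\qquad 0\ne p\in\Lambda_m,\quad e\ge0,\quad E^*\in\mathcal E_m.$$

If $m=0$, divide by the constant $p$. If $m>0$, make $p$ monic in $z_m$, divide by $p$, and apply $\mathrm{pol}$ and (5). In both cases we obtain
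$$t^eE=(t-1)I(G)\qquad\text{for some }G\in\mathcal A(\Lambda_m).$$
Theorem C now gives $t^e\widetilde F-(t-1)G=\sum\delta_vG_v$ with $G_v\in\mathcal A(\Lambda_m)$. Applying $\mathrm{sp}$ yields $F=\sum\delta_v\,\mathrm{sp}(G_v)$. ∎

## 6. Arbitrary bases

Let $H_m$ be the ring of entire functions on $\mathbb C^m$, and put
$$P_m=I(A(\Lambda_m))=\{E|_{t=1}:E\in\mathcal E_m\}\subset H_m .$$

**Proposition 6.1.** *The $\Lambda_m$-module $C_m=H_m/P_m$ is flat.*

*Proof.* We use induction on $m$. The case $m=0$ is trivial. For $m>0$, we must show that $\operatorname{Tor}_1(\Lambda_m/\mathfrak a,C_m)=0$ for every nonzero proper ideal $\mathfrak a$. After a linear change of coordinates, $\mathfrak a$ contains a polynomial $p$ that is monic in $z=z_m$, of degree $d$ say.

Weierstrass division gives
$$H_m=pH_m\oplus\bigoplus_{j<d}z^jH_{m-1}.$$
The quotient of $h$ is the Cauchy integral of $h/p$ over a large circle in the variable $z$.

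The same decomposition holds for $P_m$. Indeed, let $E\in\mathcal E_m$. By (5), the series $E-p\cdot\mathrm{pol}(E/p)$ lies in $\mathcal E_m$. It has the form $\sum_{j<d}z^jr_j$ with $r_j\in\Lambda_{m-1}[[t]]$. Differentiating in $z$ and setting $z=0$ shows that $r_j\in\mathcal E_{m-1}$. Now set $t=1$.

Comparing the two decompositions shows that $p$ is a non-zero-divisor on $C_m$, and that
$$C_m/pC_m\cong(\Lambda_m/p)\otimes_{\Lambda_{m-1}}C_{m-1}.$$
By induction, this module is flat over $\Lambda_m/p$. Therefore
$$\operatorname{Tor}_1^{\Lambda_m}(\Lambda_m/\mathfrak a,C_m)=\operatorname{Tor}_1^{\Lambda_m/p}(\Lambda_m/\mathfrak a,C_m/pC_m)=0,$$
as required. ∎

**Proof of Theorem A(2).** Write $\mathcal O(S)=\Lambda_m/\mathfrak a$, and lift $F$ to $F_1\in A(\Lambda_m)$. The entire function $I(F_1)$ vanishes on $S(\mathbb C)$. Since $S$ is reduced, so is its analytification. Cartan's Theorem B then gives $I(F_1)\in\mathfrak aH_m$.

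By Proposition 6.1, $P_m\cap\mathfrak aH_m=\mathfrak aP_m$. Hence there is $F_2\in\mathfrak aA(\Lambda_m)$ with $I(F_1-F_2)=0$. By Proposition 5.3, $F_1-F_2=\sum\delta_vG_v$ in $A(\Lambda_m)$. The image of this identity in $A(\mathcal O(S))$ is the required expression for $F$. ∎

## 7. Consequences

**Proof of Corollary B.** Let $\mathcal P$ be the algebra of formal exponential periods over $\overline{\mathbb Q}$ [FJ]. It is generated by symbols $[X,Y,h;\omega,\gamma]$, whose period is $\int_\gamma e^{-h}\omega$. The relations are bilinearity, functoriality and compatibility with boundary maps. The symbol of $2\pi i$ is invertible.

Let $ge^f$ involve $a$ interval variables and $b$ circle variables. Associate to it the symbol with
$$X=\mathbb A^a\times\mathbb G_m^b,\qquad Y=\bigcup_i\{x_i(x_i-1)=0\},\qquad h=-f,$$
$$\omega=g\,dx\,\frac{dy}{y},\qquad\gamma=[0,1]^a\times(S^1)^b,$$
divided by the $b$-th power of the symbol of $2\pi i$. By the Künneth formula, adding unused variables does not change this element. We obtain a linear map $\mu:A(\overline{\mathbb Q})\to\mathcal P$. Its image is a subalgebra, and $\mathrm{per}\circ\mu=I$.

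The map $\mu$ kills $\delta_yG$, which gives an exact relative twisted form. It kills $\delta_xG$ by the boundary relation. So if $\mathrm{per}(\mu(F))=0$, Theorem A(1) gives $\mu(F)=0$. ∎

Finally, we justify the description of $\mathbf P$ given in the introduction.

**Proposition 7.1.** *The ring $\mathbf P$ contains the values at all algebraic points of the following functions:*

1. *$\sum c_nt^n/n!$, where $\sum c_nq^n$ is the diagonal of an algebraic power series over $\overline{\mathbb Q}$ in any number of variables;*
2. *$\displaystyle\sum_n\frac{(a_1)_n\cdots(a_r)_n}{(b_1)_n\cdots(b_s)_n}\,t^{(s-r)n}$, where $s>r$, $a_i\in\mathbb Q$ and $b_j\in\mathbb Q\setminus\mathbb Z_{\le0}$.*

*Proof.* By Theorem 3.1, it suffices to show that the Laplace transforms lie in $\mathcal G=I(B(\overline{\mathbb Q}))$. This space contains all algebraic series. It is stable under $q\partial_q$, under $q\mapsto\lambda q^d$, and under $\sum c_nq^n\mapsto\sum c_{dn}q^n$.

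It is also stable under Hadamard products. Indeed, let $b$ and $b'$ involve disjoint variables, with integrals $\sum c_nq^n$ and $\sum c_n'q^n$. For a fresh circle variable $y$, we have $I(b(qy)\,b'(q/y))=\sum c_nc_n'q^{2n}$.

For (1), let $h(u_0,\dots,u_l)$ be algebraic with diagonal $\sum c_nq^n$. Then
$$I\Big(h\big(q/(y_1\cdots y_l),\,qy_1,\dots,qy_l\big)\Big)=\sum c_nq^{(l+1)n}.$$

For (2), put $d=s-r$ and use $(dn)!=d^{dn}\prod_{i=1}^d(i/d)_n$. By Hadamard products, it suffices to treat the series $\sum(a)_nq^n/n!$ and $\sum n!\,q^n/(b)_n$. The first is the algebraic series $(1-q)^{-a}$. For $b=l/e$ with $l,e$ positive integers, the second equals
$$(q\partial_q+b)\int_0^1\frac{e\,x^{l-1}\,dx}{1-q(1-x^e)}.$$
Negative $b$ reduce to positive $b$ by the identity $1/(b)_n=\frac{b+n}{b}\cdot 1/(b+1)_n$. ∎
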